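# The Abo–Ottaviani–Peterson conjecture for large tensor formats

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is an absolute constant $K$ such that every Segre variety of dimension $n$ in $\mathbb P^{N-1}$ with $N\ge Kn^2$ has all its secant varieties of the expected dimension. The exponent $2$ is optimal. We also prove the full Abo–Ottaviani–Peterson conjecture for all tensors of sufficiently large order, and for all formats with four sufficiently large sides. There are applications to identifiability, to Grassmannians, and to Terracini's problem on simultaneous sums of powers.

## 1. Introduction

We work over $\mathbb C$. For a nondegenerate variety $X\subset\mathbb P(V)$, put
$$n=\dim X,\qquad N=\dim V,\qquad \rho=N/(n+1).$$
We call $X$ *nondefective* if every secant variety $\sigma_s(X)$ has the expected dimension $\min\{s(n+1),N\}-1$. The generic rank is then $\lceil\rho\rceil$.

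Let $X=\mathbb P^{a-1}\times Y$, where $Y\subset\mathbb P^{M-1}$ has dimension $m$. Ballico, Bernardi, Catalisano and Chiantini [BBCC] showed that $\sigma_s(X)$ governs both the dimension and the identifiability of the Grassmann secant varieties of $Y$, and hence of linear systems of tensors. They computed $\dim\sigma_s(X)$ for $s\le a$. Comparison with $a\times M$ matrices of rank $s$ forces a defect in the *unbalanced range*
$$M-m<s<\min\{a,M\}.\tag{U}$$

The central case is the Segre variety of format $n_1\ge\dots\ge n_k\ge2$, with $k\ge3$, in $V=V_1\otimes\dots\otimes V_k$. Here $\dim V_i=n_i$ and $a=n_1$.

**Conjecture** (Abo–Ottaviani–Peterson [AOP]). Outside the range (U), $\sigma_s(X)$ has the expected dimension, except in the formats $(4,4,3)$, $(2j+1,2j+1,3)$ and $(j,j,2,2)$.

### Previous results

The conjecture is known for special families, notably $(j,j,j)$ by Strassen and Lickteig [St, Li] and $(2,\dots,2)$ by Catalisano, Geramita and Gimigliano [CGG]. It is also known for $s\le6$ and for unbalanced formats [AOP].

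For arbitrary formats, and all homogeneous varieties, Blomenhofer and Casarotti [BC] obtain the expected dimension when $|s-\rho|\ge n+1$. Such bounds leave out the *critical values* $s=\lfloor\rho\rfloor,\lceil\rho\rceil$, which imply all the others.

Segre–Veronese varieties are nondefective when all degrees are at least $3$ [GO, ABGO]. With a factor of degree one, the results of [BCC, ABGO] again leave a range of $s$ undecided.

### New results

**Theorem A.** There is an absolute constant $K$ such that the following hold for every Segre variety $X$.

1. If $N\ge Kn^2$, then $X$ is nondefective.
2. If $n_4\cdots n_k\ge K$, then $\sigma_s(X)$ has the expected dimension for every $s$ outside (U).

In particular, the conjecture holds for every format of order $k\ge3+\log_2K$.

The defective formats $(j,j,2,2)$ have $N=n^2$, so (1) is sharp up to the constant. For three factors, (1) gives the generic rank $\lceil abc/(a+b+c-2)\rceil$ whenever $a\ge b\ge c$ and $bc\ge9Ka$.

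**Theorem B.**

1. If $N\ge Kn^2$, a general tensor of rank $s\le\rho-1$ has a unique decomposition.
2. For each $k$ there is a constant $K_k$ such that, if $N\ge K_kn^2$ and $\rho$ is an integer, a general tensor has at least $2^{\lfloor\rho/24\rfloor}$ minimal decompositions.

Part (2) proves, in this range, the conjecture of Hauenstein, Oeding, Ottaviani and Sommese on perfect formats [HOOS, Conjecture 1.3].

By a *homogeneous variety* we mean the closed orbit in the projectivization of an irreducible representation of a connected group.

**Theorem C.** Let $X$ be one of the following:

- a Segre–Veronese variety whose factors of dimension at least $2$ have total degree at least $3$;
- a Segre variety with at least six factors;
- a Grassmannian $\mathrm{Gr}(j,\mathbb C^r)$ with $3\le j\le r-6$.

If $N\ge27(n+2)^3$, then $X$ is nondefective.

Thus the Baur–Draisma–de Graaf conjecture [BDG] holds for all but finitely many Grassmannians with $4\le j\le r/2$.

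**Theorem D.** Let $Y\subset\mathbb P^{M-1}$ be homogeneous of dimension $m$, with affine second osculating spaces of dimension at least $3m$. If $M\ge42m^2$ and $a\ge2m$, then $\sigma_s(\mathbb P^{a-1}\times Y)$ has the expected dimension for every $s$ outside (U).

Theorem C for $a<2m$ and Theorem D for $a\ge2m$ give the following answer to the problem of [Te].

**Corollary.** Let $m\ge2$, $d\ge3$ and $M=\binom{m+d}d\ge729m^3$. For every $a\le M$, the least number of $d$-th powers whose span contains $a$ general forms of degree $d$ on $\mathbb P^m$ is $\max\{a,\lceil aM/(a+m)\rceil\}$.

This covers all but finitely many pairs $(m,d)$ with $m\ge2$ and $d\ge4$.

The constant $K$ is effective but very large, and we do not compute it. We do not settle the formats in which both $N<Kn^2$ and $n_4\cdots n_k<K$.

### Method

We let tangent spaces collide so that the limit is a fixed subspace together with freely moving vectors. Lemma 3 then reduces a critical problem to two problems, one strictly below the critical size and one strictly above it. These have enough slack to absorb rounding errors. Repeating this at successively smaller scales gives Theorem A(1). Vector bundles on an elliptic curve handle the remaining formats of Theorem A(2).

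## 2. Systems of subspaces

Let a connected algebraic group $G$ act irreducibly on $V$. A *system* $\mathcal F=(F_1,\dots,F_t)$ is a list of subspaces, each considered up to translation by $G$. Sums and multiples of systems denote concatenation. We define:

- the *weight* $|\mathcal F|=\sum\dim F_i$;
- the *excess* $e(\mathcal F)=|\mathcal F|-N$;
- the *span* $W=\sum g_iF_i$, for general $g_i\in G$.

The system is *independent* if this sum is direct, *spanning* if $W=V$, and *regular* if it is one or the other.

By semicontinuity, regularity can be checked with any special choice of the $g_i$. More generally, call $F$ a *limit* of $\mathcal E=(E_i)$ if it lies in the closure, in the Grassmannian, of the set of direct sums $\bigoplus g_iE_i$. If $\mathcal R+F$ is regular, so is $\mathcal R+\mathcal E$. Adding one-dimensional members, which we call *points*, preserves regularity.

We identify points of projective varieties with nonzero vectors, and write $T=T_x\subset V$ for the affine tangent space. By Terracini's lemma, a homogeneous variety is nondefective if and only if $sT$ is regular for the critical values of $s$.

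Part (a) of the next lemma is a form of the stationarity lemma of [BC], which builds on ideas of Ådlandsvik and Nenashev.

**Lemma 1.** Let $E$ be a subspace with $E\cap W\ne0$ for general $g_i$.

(a) The system $\mathcal F$ becomes spanning after adding at most $\dim E-1$ further copies of its members.

(b) Let $V=A\otimes U$, $G=GL(A)\times G'$ and $E=A\otimes y$. If every $F_i$ contains a $GL(A)$-stable subspace of codimension at most $\phi$, then $N\le\dim W+\phi\dim A$.

*Proof.* (a) If $E\cap W$ does not depend on the general $g_i$, then all its translates lie in $W$. Hence $W=V$ by irreducibility. Otherwise it depends on some $g_i$, and adding another copy of $F_i$ increases $\dim(E\cap W)$. This can happen at most $\dim E-1$ times.

(b) Fix general translates of the $F_i$, and take $y$ general in its $G'$-orbit. Run the same process, now translating only by $GL(A)$. Each step increases $\dim W$ by at most $\phi$. At the end $E\cap W$ is nonzero and $GL(A)$-stable, so it equals $E$. The enlarged span contains $A\otimes y$ for general $y$, and is therefore $V$. ∎

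**Corollary 2.** Suppose all members have dimension at most $f$. If $e(\mathcal F)\le-f^2$, then $\mathcal F$ is independent. If all members are equal and $e(\mathcal F)\ge f^2$, then $\mathcal F$ is spanning.

*Proof.* In a dependent system some member meets the span of the others, so Lemma 1(a) gives $N<|\mathcal F|+f^2$. For the second statement, remove $f-1$ members. The rest is still dependent, so by Lemma 1(a) it becomes spanning when they are restored. ∎

The next lemma is a symmetric version of Rado's argument on independent transversals [Ra].

**Lemma 3 (sandwich).** Let $\mathcal R,\mathcal E$ be systems, $F_-$ a subspace, and $E_1,\dots,E_r\subset V$ irreducible cones. Assume that $F_-\oplus\langle u_1,\dots,u_r\rangle$ has dimension $\dim F_-+r$ and is a limit of $\mathcal E$, for general $u_j\in E_j$. Assume also:

1. $\mathcal R+tF_-$ is regular;
2. for every $j$, the system $\mathcal R+tF_+^j$ is spanning, where $F_+^j=\langle F_-,E_j\rangle$.

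Then $\mathcal R+t\mathcal E$ is regular. If the stabilizer of $F_-$ contains a subgroup permuting the $E_j$ transitively, one may use $F_+=\langle F_-,E_1,\dots,E_r\rangle$ in place of $F_+^j$.

*Proof.* Let $W_-$ be the span of $\mathcal R+tF_-$, involving the translates $g_iF_-$. We may assume that this system is independent, since otherwise $W_-=V$. Choose general $u_{ij}\in g_iE_j$ and put $W=W_-+\langle u_{ij}\rangle$.

If the $u_{ij}$ are independent modulo $W_-$, we are done. Otherwise some $u_{ij}$ lies, for general parameters, in the span of $W_-$ and the other vectors. Since $u_{ij}$ is general once these are fixed, $g_iE_j\subset W$. By symmetry this holds for every $i$, and in the transitive case for every $j$ as well. Hence $W=V$. ∎

We also use the splitting method of [AOP]. Let $V=A\otimes U$, $G=GL(A)\times G'$ and $A=\bigoplus A_j$. Say that $F$ is *placed in* $A_j$ if
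$$F=F^0+A\otimes Y_F,\qquad A_j\otimes Y_F\subset F^0\subset A_j\otimes U.$$
Such an $F$ contributes $F^0$ to the $j$-th *part*. To each other part it contributes its *shadow* $A_l\otimes Y_F$. If every member is placed somewhere, each part is a system for $GL(A_l)\times G'$.

**Lemma 4 (splitting).** If all parts are independent, so is the system. The same holds for spanning.

*Proof.* Translate each member placed in $A_j$ by a general element of $GL(A_j)\times G'$. This puts all parts in general position simultaneously, and the span is the direct sum of their spans. ∎

## 3. Three colliding points

The collision of three double points in a plane is classical; see [GO] for collisions in the study of defectivity. We use the fact that its limits contain a pencil.

**Lemma 5.** For each variety listed in Theorem C, with no assumption on $N$, there are subspaces $P_-\subset P_+$ of dimensions $3n+2$ and $3n+4$ such that every subspace strictly between them is a limit of $3T$.

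*Proof.* In a standard affine chart, $V^*$ is a graded space of polynomials containing all those of degree at most $1$. We will choose linear coordinates $x,y,w_1,\dots,w_{n-2}$ such that $V^*$ surjects onto $\mathbb C[x,y,w]/I$, where
$$I=(w)^2+(w)(x,y)^2+(x,y)^4.$$
This ideal has colength $3n+4$.

Grant this for now. Take a triangle in the plane $w=0$, with sides $\ell_i=0$, and shrink it homothetically to the origin. The ideal of the three double points at its vertices contains $(w)^2$, the products $w_h\ell_i\ell_j$ for $i\ne j$, the products of any two such conics $\ell_i\ell_j$, and $\ell_1\ell_2\ell_3$.

The limit ideal therefore contains $I+(\varphi)$, where $\varphi$ is the leading form of $\ell_1\ell_2\ell_3$. Both ideals have colength $3n+3$, so they are equal. Thus $(\mathbb C[x,y,w]/(I,\varphi))^*\subset V$ is a limit of $3T$ for general binary cubics $\varphi$, and hence for all nonzero ones. Take for $P_+$ and $P_-$ the duals of the quotients by $I$ and by $(I,x^3,y^3)$.

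It remains to find a plane $\Pi=\{w=0\}$ such that:

(i) the cubics in $V^*$ restrict onto all cubics on $\Pi$;

(ii) every quadric lies in $V^*+(w)^2$.

*Products.* Choose two-dimensional spaces $L_1,L_2,L_3$ of coordinates with $L_1L_2L_3\subset V^*$, such that each factor of degree one is involved in at most one of them. In the first case of Theorem C, use the factors of dimension at least $2$, repeated according to their degrees. In the second case, use three pairs of factors.

For general $\Pi$, each $L_j$ maps onto $\Pi^*$, which gives (i). A quadratic monomial missing from $V^*$ is a product $\xi\xi'$ of coordinates of one factor of degree one. Choose $\eta,\eta'$ from two of the $L_j$ not involving that factor, agreeing with $\xi,\xi'$ on $\Pi$. Then $\xi\xi'\equiv(\xi-\eta)(\xi'-\eta')$ modulo $V^*$, which gives (ii).

*Grassmannians.* Here $V^*$ is spanned by the minors of a matrix $(x_{pq})$. Define $\Pi$ by $x_{p,2p-1}=x$ and $x_{p,2p}=y$ for $p=1,2,3$, with all other entries zero. Call these six entries special. The $3\times3$ minors give (i).

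For (ii), work modulo $V^*+(w)^2$, where $x_{pq}x_{uv}\equiv x_{pv}x_{uq}$. Products of two nonspecial entries vanish. So do products of special entries from different rows, by the exchange relation.

Suppose $x_{pq}$ is special and $x_{uv}$ is not. We may replace $x_{pq}$ by any of the three special entries with the same restriction to $\Pi$. Choose one with $p\ne u$ and $v\notin\{2p-1,2p\}$. The exchange then produces two nonspecial entries.

Finally, for special $\xi,\xi'$ in one row, use $(\xi-\eta)(\xi'-\eta')$ with $\eta,\eta'$ taken from the other two rows. ∎

**Proof of Theorem C.** Write a critical $s$ as $3t+r$ with $0\le r\le2$, and put $f=3n+3$. Then $t\ge9(n+2)^2=(f+3)^2$. Hence
$$e(rT+tP_-)\le n-t\le-f^2,\qquad e(tP_+)\ge t-3n-2\ge(f+1)^2.$$
Apply Corollary 2, and then Lemma 3 with $\mathcal E=3T$ and $E_1$ a complement of $P_-$ in $P_+$. ∎

## 4. Descent through scales

Write a Segre variety as $\mathbb P(A)\times\mathbb P(B)\times Z$, where $Z\subset\mathbb P(C)$ and $C=V_3\otimes\dots\otimes V_k$. Put $c=\dim C$ and $z=\dim Z$. The dimensions $a,b$ of $A,B$ start as $n_1,n_2$ and decrease during the proof. Fix four-dimensional subspaces $A_0\subset A$ and $B_0\subset B$.

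**Proposition 6.** For every $\kappa\ge1$ there is a $K$ such that, if $z\le\kappa n_2$ and $N\ge Kn^2$, then $sT$ is regular for critical $s$.

More generally, let $S_1,S_2$ each be a direct sum of at most six tangent spaces at points of $\mathbb P(A_0)\times\mathbb P(B_0)\times Z$. Regularity persists if at most $s/4$ of the tangent spaces are replaced by copies of $S_1,S_2$ of the same total weight.

Throughout the proof, implied constants depend only on $\kappa$. We choose integers $D\ll H\ll R\ll K$, each sufficiently large in terms of $\kappa$ and its predecessors. Since $K\le c\le2^z$ and $z\le\kappa n_2$, the numbers $c,z,n_2$ are as large as we wish. In particular $n_3\ge4$ or $k\ge6$, so Lemma 5 applies.

### 4.1 Combs and shapes

For $\zeta\in Z$, call $A\otimes\beta\otimes\zeta$ an *$A$-rod* and $\alpha\otimes B\otimes\zeta$ a *$B$-rod*.

Let $B''\subset B$ have basis $\beta_1,\dots,\beta_r$, and let $\Pi\subset T_\zeta$ be a nonzero subspace not containing $\zeta$. Define the *combs*
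$$F_-=\alpha\otimes B\otimes\zeta+A\otimes B''\otimes\zeta,\qquad F_+=F_-\oplus(\alpha\otimes B''\otimes\Pi).$$
For nonzero $\pi_j\in\Pi$, take curves $\zeta_j(\epsilon)=\zeta+\epsilon\pi_j+\cdots$ in the cone over $Z$. As $\epsilon\to0$,
$$\alpha\otimes B\otimes\zeta+\sum_jA\otimes\beta_j\otimes\zeta_j(\epsilon)\ \longrightarrow\ F_-\oplus\langle\alpha\otimes\beta_j\otimes\pi_j\rangle_j.$$
Indeed the limit contains the right side, which has dimension $b+ra$. So the transitive form of Lemma 3 applies, with $\mathcal E$ consisting of one $B$-rod and $r$ $A$-rods.

For $r=1$ and $\dim\Pi=2$, we call $F_\pm$ *crosses*. They have dimension $a+b\pm1$.

A *shape* is a subspace of the form
$$F=F_0+A\otimes Y_A+B\otimes Y_B,$$
where $Y_A\subset B_0\otimes C$ and $Y_B\subset A_0\otimes C$ have dimension at most $6$, and
$$A_0\otimes Y_A+B_0\otimes Y_B\subset F_0\subset A_0\otimes B_0\otimes C,\qquad\dim F_0=O(z).$$
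The same data define a subspace for all $a,b\ge4$, with
$$\dim F=\dim F_0+(a-4)\dim Y_A+(b-4)\dim Y_B.\tag{1}$$
A shape can be placed in any summand of $A$ or $B$ of dimension at least $4$. Its shadows $A\otimes Y_A$ and $B\otimes Y_B$ are again shapes.

Tangent spaces, rods, crosses and $S_1,S_2$ are shapes. So are $P_\pm$. Indeed, the three points in Lemma 5 can be taken in $\mathbb P(A_0)\times\mathbb P(B_0)\times Z$, so all members of the pencil are shapes. Any two of them share a hyperplane, so they have the same $Y_A$ and $Y_B$. Hence their sum and intersection are shapes.

These shapes and their shadows form a list of bounded length, closed under taking shadows. We use only this list.

Call tangent spaces and crosses *cells*. Their shadows are rods. For a system, let $\nu$ be the number of cells, let $\nu_A$ be $\nu$ plus the number of $A$-rods, and define $\nu_B$ similarly. Shadows of $P_\pm,S_1,S_2$ are not counted.

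Now split $A$, and then $B$ within each part. Each time, distribute the members of each shape in proportion to the dimensions of the summands, with rounding errors less than $1$. By (1), a resulting system in dimensions $a'\times b'\times c$ satisfies
$$\frac{e'}{a'b'}=\frac e{ab}+O\!\left(\frac{a'+b'+z}{a'b'}\right).\tag{2}$$
Splitting $A$ preserves $\nu_A$, and splitting $B$ preserves $\nu_B$. Therefore
$$\frac{\nu_A'}{b'}=\frac{\nu_A}b+O(1/b'),\qquad\frac{\nu_B'}{a'}=\frac{\nu_B}a+O(1/a'),\qquad\nu'=\frac{a'b'}{ab}\nu+O(1).\tag{3}$$

### 4.2 The descent

Put $w_0=\lfloor z/(8\kappa R)\rfloor$, which is large. The *scales* are the numbers $8^iw_0$ for $i\ge0$. A *block of scale $w$* is a system of shapes with
$$w\le a<2w,\qquad Rw\le b<2Rw.$$
In a block we have $a\le2b/R$ and $z=O(b)$, so every shape has dimension $O(b)$.

Apply the following step to the initial system, and then to every resulting block of scale greater than $w_0$.

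> Let $w$ be the scale with $8Rw\le b<64Rw$, and put $t=\lceil Dab/w\rceil=O(DRa)$.
>
> In the initial system, replace $3t$ tangent spaces by $tP_-$ or by $tP_+$. In a block, replace $t$ rods of each kind by $t$ crosses $F_-$ or by $t$ crosses $F_+$. This gives two systems $\mathcal F_\pm$, of excess $e\pm t$.
>
> Split both systems proportionally into blocks of scale $w$.

The splitting is possible because every integer at least $w$ is a sum of integers in $[w,2w)$, and likewise for $Rw$.

*There are enough members.* We have $s\ge Kn_1/4$, so the first step is possible and leaves $s_1\ge s/2$ tangent spaces. Put $p=s_1/n_2$ and $q=s_1/n_1$. Then
$$p\ge q\ge K/8,\qquad p\ge2\eta c,\qquad\text{where }\eta=\frac1{8(2+\kappa)}.$$
The errors in the first two formulas of (3) form geometric series. Thus every block has $\nu_A=(p+O(1))b$ and $\nu_B=(q+O(1))a$.

Always $\nu\le\nu_B$ and $b'\le b/4$, so the third formula gives $\nu\le qa/3$ in every block. Consequently,
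$$\text{every block has at least }pb/2\ A\text{-rods and at least }qa/2\ B\text{-rods}.\tag{4}$$
Both numbers exceed the $t$ required by the next step.

*The excess is controlled.* We claim that every block of scale $w$ satisfies
$$|e|\le2Dab/w.\tag{5}$$
Before a step with target scale $w$, we have $|e|/(ab)\le D/(4w)$. For the initial system this follows from $|e|\le n=O(n_1)$. For a block it is (5) at scale $8w$.

By (2), the new blocks have
$$\frac{e'}{a'b'}=\frac e{ab}\pm\frac Dw+O(1/w).$$
For large $D$ this proves (5). It also shows that blocks from $\mathcal F_-$ have negative excess and blocks from $\mathcal F_+$ have positive excess.

If all the new blocks are regular, Lemma 4 shows that $\mathcal F_-$ is independent and $\mathcal F_+$ is spanning. Lemma 3 then shows that their parent is regular. It remains to treat the blocks of scale $w_0$.

### 4.3 The last scale

Let $\mathcal F$ be such a block. Then $a$ is large, and
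$$a\le2b/R,\qquad b\le z<c,\qquad|e|\le4Db.$$
By (4), it has at least $\eta bc$ $A$-rods and at least $qa/2$ $B$-rods.

Form $t=Ha$ combs with $r=\lfloor\eta b/4\rfloor$ and $\dim\Pi=a$. There are enough rods because $H\ll R\ll K$. The resulting systems satisfy
$$e(\mathcal F_-)=e-tr,\qquad e(\mathcal F_+)=e+tr(a-1).$$

**Claim 1.** *After its $A$-rods are deleted, $\mathcal F_+$ is independent. Hence the same holds for $\mathcal F_-$.*

Let $\mathcal G$ be $\mathcal F$ without its $A$-rods. Then $|\mathcal G|\le(1-\eta/2)abc$. Split $B=B'\oplus B''$ with $\dim B''=r$. Place the new combs in $B''$ and everything else in $B'$.

The $B'$-part is $\mathcal G$ with $B'$ in place of $B$. Its excess is at most $-\eta abc/4\le-\eta ab^2/4$, and its members have dimension $O(b)$. Since $a$ is large, it is independent by Corollary 2.

The $B''$-part is $B''$ tensored with a system in $A\otimes C$. That system consists of the spaces $Y_B$ of the members of $\mathcal G$, and $t$ copies of $A\otimes\zeta+\alpha\otimes\Pi$. Its members have dimension at most $2a$. Since $a\le2c/R$, its weight is at most
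$$(1-\eta/2)ac+2Ha^2\le ac-4a^2.$$
Corollary 2 and Lemma 4 prove the claim.

**Claim 2.** *$\mathcal F_-$ is independent.*

Otherwise, by Claim 1, an $A$-rod meets the span of the other members. Every member, including the comb $F_-$, contains a $GL(A)$-stable subspace of codimension $O(b)$. Lemma 1(b) gives $tr-e\le O(ab)$. But $tr\ge H\eta ab/8$ and $e\le4Db$, a contradiction for large $H$.

**Claim 3.** *$\mathcal F_+$ is spanning.*

Set aside $a$ of the new combs and $a$ members of each shape, or all members of that shape if there are fewer. This removes weight $O(a^2b)$. Since $tr(a-1)\ge H\eta a^2b/16$, the remaining system has positive excess and is dependent.

By Claim 1, one of its $A$-rods meets the span of its other members. By Lemma 1(a), it becomes spanning after adding at most $a-1$ copies of its members. These copies are among those set aside.

Lemma 3 now shows that $\mathcal F$ is regular. This proves Proposition 6. ∎

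## 5. One long factor

Let $X=\mathbb P(A)\times Y$ with $Y\subset\mathbb P(U)$ homogeneous, and keep the notation $a,m,M$ of the introduction. A *rod* now means $A\otimes y$ with $y\in Y$. It is the shadow of the tangent space $A\otimes y+\alpha\otimes T_y$. When $A$ is split into lines, we call the parts *slices*.

**The case $a>M-m$** is known (see [BBCC, Theorem 5.4]), and we recall the short proof. One tangent space together with points is always regular. If $s\le M-m$, place at most one tangent space in each slice; all slices are independent. If $s\ge a$, place at least one in each slice; all slices span. If $s\ge M$, the rods alone span. This covers every $s$ outside (U).

From now on assume $2m\le a\le M-m$. Let $s$ be critical, and put $\mu=M-s$ and $q=\lfloor\mu/m\rfloor$. Then
$$m\le\mu\le\frac{mM}{a+m}+1\le\frac M3+1.\tag{6}$$
Let $\mathcal P(w,t)$ be the system of $t$ tangent spaces and $s-t$ rods in $\mathbb C^w\otimes U$. Its excess is $tm-w\mu$.

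**Lemma 7.** The system $sT$ is regular provided $\mathcal P(w,t)$ is regular whenever
$$1\le w\le m,\qquad t\in\{\lfloor w\mu/m\rfloor,\lceil w\mu/m\rceil\}.\tag{7}$$

*Proof.* A tangent space contains a rod, so the hypothesis implies regularity of $\mathcal P(w,t)$ for all $t$. Split $A$ into summands of dimension $m$ and a last summand of dimension at most $m$. Place $\mu$ tangent spaces in each of the former until they run out, and place any remainder in the last. All parts are regular, and no two have excesses of opposite sign. Apply Lemma 4. ∎

For $(w,t)$ as in (7), we have $qw\le t\le(q+1)w$ and $t\le\mu$. In the rest of this section and in the next, $A=\mathbb C^w$.

**Proof of Theorem D.** Let $y(u)=y+y_1(u)+y_2(u)+\cdots$ be a local parametrization of $Y$, with $y_i$ homogeneous of degree $i$ in $u\in\mathbb C^m$. For general $u_1,\dots,u_m$, the vectors $y_2(u_j)$ are independent modulo $T_y$. Hence
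$$T_{\alpha\otimes y}+\sum_{j=1}^mA\otimes y(\epsilon u_j)\ \longrightarrow\ (A\otimes T_y)\oplus\langle\alpha\otimes y_2(u_j)\rangle_j.$$
So Lemma 3 applies with $F_-=A\otimes T_y$ and $F_+=F_-+\alpha\otimes T^{(2)}_y$, where $T^{(2)}_y$ is the second osculating space.

Perform this replacement on $t'=t-(q-1)w$ tangent spaces of $\mathcal P(w,t)$. We have $w\le t'\le2w$. There are enough rods, because $s-t\ge M-2\mu\ge2m^2$.

Split into slices, placing $q-1$ of the remaining tangent spaces in each. For $\mathcal F_-$, each slice has weight $s+(q-1)m\le M$.

For $\mathcal F_+$, place one copy of $F_+$ in each slice and shrink the other copies to $F_-$. Also shrink $T^{(2)}_y$ to a $3m$-dimensional space containing $T_y$. Each slice then has weight $s+(q+1)m-1\ge M$.

In either kind of slice, the members other than points have dimension at most $3m$. Their total weight is at most
$$(q-1+2m)(m+1)+2m-1\le\tfrac23M+5m^2\le M-9m^2.$$
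They are independent by Corollary 2, so every slice is regular. Lemmas 4, 3 and 7 finish the proof. ∎

## 6. Near the unbalanced range

Keep the notation of Section 5, and let $Y=\mathbb P(B)\times Z$ be a Segre variety as in Section 4. Thus $M=bc$ and $m=b-1+z$.

**Proposition 8.** Fix $Q$. Suppose that $\mu\le Qm$, $b\ge100z$ and $\mu z\le s$, and that $n_4\cdots n_k$ is sufficiently large in terms of $Q$. Then $\mathcal P(w,t)$ is regular for all $(w,t)$ in (7).

*Proof.* If $t=1$, then $w=1$ and the statement is trivial. Assume $t\ge2$.

Choose a basis $\zeta,\zeta^1,\dots,\zeta^z$ of $T_\zeta$ in which each $\zeta^j\in Z$ differs from $\zeta$ in one factor. For $\zeta^z$, take that factor to be $V_3$. Put $T'=\langle\zeta,\zeta^1,\dots,\zeta^{z-1}\rangle$ and
$$F_-=T_{\alpha\otimes\beta\otimes\zeta}+A\otimes\beta\otimes T'.$$
For general $\beta^j\in B$,
$$T_{\alpha\otimes\beta\otimes\zeta}+\sum_{j<z}A\otimes(\beta+\epsilon\beta^j)\otimes\zeta^j\ \longrightarrow\ F_-\oplus\langle\alpha\otimes\beta^j\otimes\zeta^j\rangle_{j<z}.$$
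Apply Lemma 3 to all $t$ tangent spaces, with $E_j=\alpha\otimes B\otimes\zeta^j$. The lower system $\mathcal F_-$ consists of $tF_-$ and $s-tz$ rods. Its excess is $tb-w\mu$.

Write $(\alpha_i,\beta_i,\zeta_i,T_i')$ for the data of the $i$-th copy, and put $\Lambda_0=\sum\beta_i\otimes T_i'$. We will use the following observation twice.

> $(*)$ Suppose $\dim\Lambda_0=tz$. Let $\Lambda\subset U$ have dimension $s$ and be spanned by $\Lambda_0$ and points of $Y$. Then the $s-tz$ rods can be positioned so that, together with $A\otimes\Lambda_0$, they span $A\otimes\Lambda$.

Write $B=B_1\oplus B_2$, where $B_1$ is a direct sum of $\lfloor b/200\rfloor$ planes. Choose the $\beta_i$ pairwise nonproportional and distributed evenly among these planes. Each plane contains at most $J$ of them, where $J$ depends only on $Q$.

### Step 1: an elliptic curve

Let $\Gamma$ be an elliptic curve. We use these standard facts; see [At] for those on semistability.

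- Semistable bundles of every rank and degree exist, and their tensor products are semistable.
- A semistable bundle of degree $d\ne0$ has $h^0=\max\{d,0\}$. For $d=0$, the same holds after a general twist of degree zero.
- A bundle whose Harder–Narasimhan slopes all exceed $1$ is globally generated.
- If $\mathcal E,\mathcal E'$ have equal rank and $\mathcal Hom(\mathcal E,\mathcal E')$ is globally generated, then a general map $\mathcal E\to\mathcal E'$ is injective. By Bertini, its cokernel is a sum of length-one sheaves at distinct points, avoiding any given finite set.
- Multiplication of sections of two line bundles of degree at least $2$ is surjective, unless they are isomorphic and of degree $2$.

For each $i\ge3$, map $\Gamma$ to $\mathbb P(V_i)$ by a general complete linear series of degree $n_i$. Group these factors by the parity of $i$, so that $C=C_1\otimes C_2$. The corresponding line bundles $L_1,L_2$ have degree as large as we wish in terms of $Q$. The maps $C_j^*\to H^0(L_j)$ and $C^*\to H^0(L)$ are onto, where $L=L_1\otimes L_2$.

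Choose a semistable bundle $\mathcal A$ of rank $w$ and degree $-t$, and an exact sequence
$$0\to\mathcal A\to A^*\otimes\mathcal O_\Gamma\to\bigoplus_{i=1}^t\mathbb C_{p_i}\to0,$$
where the $p_i$ are distinct and $\Gamma\to\mathbb P(V_3)$ is unramified at each of them. For $t>w$ the facts above provide this. For $t=w$, take $\mathcal A=\bigoplus\mathcal O(-p_i)$.

The map to $\mathbb C_{p_i}$ defines $\alpha_i\in A$. Let $\zeta_i\in Z$ be the image of $p_i$, and let $\ell_i\subset C$ be the affine tangent space of $\Gamma$ there. Since $\Gamma\to\mathbb P(V_3)$ is unramified at $p_i$, we can choose the translate $T_i'$ with $T_i'\cap\ell_i=\mathbb C\zeta_i$.

We claim that, for $v_i\in T_i'$,
$$\sum\beta_i\otimes v_i\in B\otimes\langle\Gamma\rangle\quad\Longrightarrow\quad v_i\in\mathbb C\zeta_i\text{ for all }i.\tag{8}$$
It suffices to consider the at most $J$ indices belonging to one plane. Let $\Delta=\sum p_i$ over these indices. If $f_j\in C_j^*$ vanish on $\Delta$, then $f_1\otimes f_2$ annihilates every $T_{\zeta_i}$. Such products span $H^0(L(-2\Delta))$. Hence $\langle\Gamma\rangle\cap\sum T_{\zeta_i}\subset\sum\ell_i$, and the sum in (8) lies in $B\otimes\sum\ell_i$.

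The tangent spaces of $\Gamma$ at these $p_i$ are independent in each $C_j$. Together with complements, they decompose $C_1\otimes C_2$ into matrix blocks. The space $\ell_i$ lies in block $(i,i)$, and $v_i$ is supported in block row and column $i$.

An off-diagonal block involves at most two of the $v_i$, whose coefficients $\beta_i$ are independent. So all off-diagonal components vanish. The diagonal blocks now give $v_i\in\ell_i\cap T_i'$, which proves (8).

The vectors $\beta_i\otimes\zeta_i$ are independent. Thus (8) gives $\dim\Lambda_0=tz$. Dually, it shows that restriction to $\Gamma$ maps $\Lambda_0^\perp$ onto $H^0(\mathcal G_0)$, where
$$\mathcal G_0=\ker\Big(B^*\otimes L\xrightarrow{(\beta_i)}\bigoplus_i\mathbb C_{p_i}\Big).$$
The tangent space of $Y$ at $\beta_i\otimes\zeta_i$ is $B\otimes\zeta_i+\beta_i\otimes(T_i'+\ell_i)$. Hence an element of $\Lambda_0^\perp$ annihilates it exactly when the corresponding section of $\mathcal G_0$ vanishes at $p_i$.

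### Step 2: the lower system is regular

Choose a semistable bundle $\mathcal G$ of rank $b$ and degree $\mu$ with
$$h^0(\mathcal A\otimes\mathcal G)=\max\{w\mu-tb,0\}.$$
The bundle $\mathcal G_0$ contains a subsheaf of full rank that is a sum of line bundles of degree at least $\deg L-J$. Its slopes are therefore at least $\deg L-J>\mu/b+1$. So $\mathcal Hom(\mathcal G,\mathcal G_0)$ is globally generated.

A general injection $\mathcal G\to\mathcal G_0$ is an isomorphism at the $p_i$. By the description of its cokernel, $H^0(\mathcal G)$ is cut out of $H^0(\mathcal G_0)$ by vanishing at points of $\mathbb P(B)\times\Gamma\subset Y$.

Impose these points on $\Lambda_0^\perp$. Then impose further points of $Y$ whose evaluations form a basis of the dual of the kernel of restriction to $\Gamma$. We obtain a space $\Lambda$, spanned by $\Lambda_0$ and points of $Y$, such that restriction gives $\Lambda^\perp\cong H^0(\mathcal G)$. In particular $\dim\Lambda=M-\mu=s$.

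Position the rods by $(*)$. The annihilator of the resulting span of $\mathcal F_-$ is
$$\{h\in A^*\otimes H^0(\mathcal G):h(\alpha_i)\text{ vanishes at }p_i\text{ for all }i\}=H^0(\mathcal A\otimes\mathcal G).$$
It has the expected dimension, so $\mathcal F_-$ is regular.

### Step 3: the upper systems span

Fix $j$. The space $F_+^j$ contains $\alpha\otimes B\otimes\lambda$, where $\lambda=\langle\zeta,\zeta^j\rangle$. Keep the $\beta_i$, but now use general translates in $C$. We still have $\dim\Lambda_0=tz$.

Let $(e_l)$ be a basis of $B_2$, whose dimension $b_2$ is at least $0.98m$. Apply $(*)$ with
$$\Lambda=(B_1\otimes C)\oplus\bigoplus_le_l\otimes\Lambda_l.$$
Here the $\Lambda_l$ are spanned by general points of $Z$, with codimensions at most $\delta=\lceil\mu/b_2\rceil$ and summing to $\mu$. It suffices to choose the $\alpha_i$ so that the $t$ spaces $\alpha_i\otimes\lambda_i$ span $A\otimes\bar C$, where $\bar C$ is the quotient of $C$ by $c-\delta$ general points.

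Suppose first that $\delta\le2q$. By Corollary 2, any $q$ of the $\lambda_i$ are independent in $C$, so they span $\bar C$. Since $t\ge qw$, we can place $q$ of them in each slice.

Otherwise, the bound $\delta\le\lceil(q+1)/0.98\rceil$ forces $q=1$, $\delta=3$ and $\mu>1.96m$. Then $t\ge\max\{2,\lfloor1.96w\rfloor\}\ge\lceil3w/2\rceil$. Split $A$ into planes and at most one line. Two of the $\lambda_i$ suffice for the line. We show that three suffice for a plane.

Projection from $c-6$ general points identifies the quotient with $\lambda_1\oplus\lambda_2\oplus\lambda_3$. It is dominant on $Z$, because $z\ge5$, so a tangent space and these points span $C$. Thus $\bigoplus\lambda_i\to\bar C$ is a general projection, and the images of the $\lambda_i$ are planes with independent equations. It follows that
$$\alpha_1\otimes\lambda_1,\qquad\alpha_2\otimes\lambda_2,\qquad(\alpha_1+\alpha_2)\otimes\lambda_3$$
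span $\langle\alpha_1,\alpha_2\rangle\otimes\bar C$.

Both hypotheses of Lemma 3 hold, and the proposition follows. ∎

## 7. Proofs of Theorems A and B

Return to $a=n_1$ and $b=n_2$. For the Segre variety $Y$ of the last $k-1$ factors,
$$\dim T_y^{(2)}=1+m+\tfrac12\Big(m^2-\sum_{i\ge2}(n_i-1)^2\Big)\ge1+m+\frac{mz}2.$$
So the osculating hypothesis of Theorem D holds when $z\ge4$.

**Proof of Theorem A(1).** If $z\le40b$, apply Proposition 6 with $\kappa=40$.

Otherwise $k\ge6$ and $\theta=m/(b-1)>40$. Since $x^{1/(x-1)}$ is decreasing, $M\ge b^\theta$. Hence $M/m^3\ge2^{\theta-3}/\theta^3>729$. Theorem C applies if $a<2m$, and Theorem D applies if $a\ge2m$. The range (U) is empty, because $aM\ge Kn^2$ implies $M\ge a+m$. ∎

**Proof of Theorem A(2).** Let $K_1$ be a constant valid in (1), and suppose $c'=n_4\cdots n_k\ge K\gg K_1$. Since $z\le kn_3$ and $2^{k-3}\le c'$, the ratio
$$\frac c{k^2z}\ge\frac{c'}{(3+\log_2c')^3}$$
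is as large as we wish. Note also that $m\le kb$.

By (1) and the beginning of Section 5, we may assume $N<K_1n^2$ and $a\le M-m$. If $a<2m$, then $b^2c\le N<9K_1k^2b^2$, which is impossible. So $a\ge2m$.

If $M\ge42m^2$, Theorem D applies. Otherwise $bc<42k^2b^2$, so $b>c/(42k^2)\ge100z$. Moreover
$$M<K_1(a+m)^2/a\le\tfrac32K_1(a+m).$$
By (6), $\mu\le2K_1m$, and therefore $\mu z\le3K_1bz\le M/2\le s$. Proposition 8 with $Q=2K_1$, together with Lemma 7, finishes the proof. ∎

**Proof of Theorem B.** (1) Massarenti and Mella [MM, Theorem 1.5] prove that $X$ is $s$-identifiable if $(s+1)(n+1)\le N$, the Gauss map of $X$ is generically finite, and $\sigma_{s+1}(X)$ has the expected dimension. The Gauss map of a smooth nonlinear variety is finite, so Theorem A(1) gives the result.

(2) A general tensor of rank $6$ in format $(4,4,4)$ has exactly two minimal decompositions [CO, Theorem 1.3]. So does a general tensor of rank $5$ in format $(2,2,2,2,2)$ [BoC, Proposition 4.1]. Both examples appear in [BBCC, §4].

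For large $K_k$, we have $n_3\ge4$ or $k\ge5$. Hence our tensor space contains one of these two tensors, say $\tau$, supported in $A_0\otimes B_0\otimes C$.

By generic smoothness, each decomposition of $\tau$ has independent tangent spaces in the small Segre variety. They remain independent in $X$: the additional summands in the $i$-th direction are independent because the rods in that direction were. Let $S_1,S_2$ be the two direct sums.

Put $J=\lfloor\rho/24\rfloor$. Add together $J$ general translates of $\tau$ and enough general rank-one tensors to make $\rho$ summands in total. The resulting tensor has $2^J$ distinct decompositions of length $\rho$.

By Proposition 6 with $\kappa=k$, the tangent spaces of each of these decompositions have direct sum $V$. The addition map from $\rho$-tuples of rank-one tensors to $V$ is therefore a local isomorphism at each of them. So all $2^J$ decompositions persist for every nearby tensor, and a general tensor has at least $2^J$. ∎
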